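\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Disc}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Max}{\mathcal{M}}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\ddc}{dd^c}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Holomorphic Morse inequalities and the algebraicity of hyperbolic manifolds and orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact complex orbifold without entire curves is a Moishezon orbifold, by constructing a metric with positive Morse integral on its canonical bundle. No K\"ahler hypothesis is made. We then prove that a compact K\"ahler manifold is of general type as soon as its Kobayashi--Royden metric is non-degenerate on a set of positive measure. As an application, every compact Kobayashi hyperbolic complex manifold is projective, its canonical bundle is ample, and all its subvarieties are of general type. This proves Kobayashi's conjecture and one implication of Lang's conjecture.
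\end{abstract}

\section{Introduction}

The Grauert--Riemenschneider conjecture asked how to recognize from curvature that a compact complex manifold is bimeromorphic to a projective one. It was solved by Siu \cite{Siu}, and in a stronger form by Demailly \cite{Dem85} through the holomorphic Morse inequalities. Puchol \cite{Puchol} extended these results to orbifolds. Let $M$ be a compact connected complex orbifold of dimension $n\geq1$ and let $(L,h)$ be a Hermitian holomorphic orbifold line bundle. Let $M(\leq1)$ be the set where the Chern form $c_1(L,h)$ is non-degenerate and has at most one negative eigenvalue. Then, as $p\to+\infty$,
\begin{equation}\label{morse}
\dim H^0(M,L^p)\geq\frac{p^n}{n!}\int_{M(\leq1)}c_1(L,h)^n-o(p^n).
\end{equation}
If the integral is positive, then $L$ is big and $M$ is a \emph{Moishezon orbifold}, that is, it carries $n$ algebraically independent meromorphic functions \cite[Theorems 1 and 5]{Puchol}.

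This criterion starts from a metric. Hyperbolicity has long been expected to give a criterion that does not. By Brody's theorem \cite{Brody}, a compact complex manifold $M$ is Kobayashi hyperbolic if and only if every holomorphic map $\C\to M$ is constant. Kobayashi's conjecture \cite{Kob} predicts that the canonical bundle $K_M$ is then ample. It is often stated for K\"ahler manifolds; in general it includes the assertion that $M$ is projective. Lang \cite{Lang} conjectured further that a projective variety is hyperbolic if and only if all its subvarieties are of general type. Demailly \cite{Dem11} applied the Morse inequalities to the passage from general type to hyperbolicity. Here we apply them to the opposite passage.

Most earlier results assume negative curvature. Wu and Yau \cite{WY}, Tosatti and Yang \cite{TY}, and Diverio and Trapani \cite{DT} proved that $K_M$ is ample when $M$ has a K\"ahler metric of negative, or quasi-negative, holomorphic sectional curvature. The Hermitian version is a conjecture of Yang and Zheng \cite{YZ}. Subvarieties were treated by Guenancia \cite{Gue} under negative holomorphic sectional curvature, and by Boucksom and Diverio \cite{BD} for quotients of bounded domains.

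The closest result to ours is the recent preprint \cite{OAI}. Its main theorem is that a compact \emph{K\"ahler} manifold without entire curves has ample canonical bundle. We do not use that theorem, and we have not compared our argument with its proof. We claim no novelty for that case, nor for approaching it through extremal discs.

In this paper we remove the K\"ahler hypothesis and allow orbifold singularities. In the K\"ahler case we allow $M$ to contain entire curves, which gives access to singular subvarieties.\\

Let us state our results precisely. We call an orbifold \emph{hyperbolic} if every map $\C\to M$ that has local holomorphic lifts to the orbifold charts is constant.

\begin{theorem}\label{thm-orbifold}
Let $M$ be a compact connected hyperbolic complex orbifold. Then $K_M$ has a singular metric with bounded plurisubharmonic weights, and a smooth metric $h$ with
\[
\int_{M(\leq1)}c_1(K_M,h)^n>0.
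\]
The bundle $K_M$ is nef and big, and $M$ is a Moishezon orbifold.
\end{theorem}

Fix a Hermitian metric $\omega$ on $M$, and let $\D$ be the unit disc. For $x$ in the regular part $M_{reg}$, put
\[
B(x)=\sup\{|\gamma'(0)|\ :\ \gamma\colon\D\to M\text{ holomorphic},\ \gamma(0)=x\}.
\]
Thus $B(x)$ is finite exactly when the Kobayashi--Royden metric is non-degenerate at $x$.

\begin{theorem}\label{thm-kahler}
Let $M$ be a compact connected K\"ahler manifold. If $B$ is finite on a set of positive measure, then $K_M$ is big.
\end{theorem}

\begin{corollary}\label{cor}
A compact connected Kobayashi hyperbolic complex manifold is projective, its canonical bundle is ample, and each of its irreducible subvarieties is of general type. The last assertion also holds for singular Kobayashi hyperbolic projective varieties.
\end{corollary}

Here a singular variety is of general type if its resolutions are. By the Ahlfors--Schwarz lemma, Corollary \ref{cor} applies to every compact Hermitian manifold of negative holomorphic sectional curvature.

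Both theorems rest on a lower bound for volume forms. Write $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, let $\theta$ be the Chern form of the metric induced by $\omega$ on $K_M$, and set $\theta_\psi=\theta+\ddc\psi$. We call a pair $(\psi,\omega')$, formed by a smooth real function and a Hermitian metric, \emph{admissible} if
\begin{equation}\label{admissible}
\theta_\psi\leq\omega',\qquad \omega'^{\,n}\leq e^{\psi}\omega^n.
\end{equation}

\begin{theorem}\label{thm-volume}
Let $x\in M_{reg}$ with $B(x)<\infty$. Assume one of the following:
\begin{itemize}
\item[(H)] $M$ is hyperbolic;
\item[(K)] $(M,\omega)$ is a K\"ahler manifold, and some $\theta$-plurisubharmonic function is finite at $x$.
\end{itemize}
Then $\psi(x)\geq-B(x)^2$ for every admissible pair $(\psi,\omega')$.
\end{theorem}

We outline the proof. Among the discs centered at $x$, we try to maximize
\[
|\gamma'(0)|^2-\int_\D\log|\zeta|^{-2}\,\gamma^*\theta_\psi .
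\]
We deform a maximizer along a holomorphic frame of $\gamma^*TM$ that is $\omega'$-unitary on the unit circle. As in Mori's method \cite{Mori}, a small canonical degree gives large deformations: Jensen's formula shows that the frame is large at the origin if $\psi(x)$ is very negative. The second variation would then be positive, which is impossible at a maximum.

The difficulty is that a maximizer need not exist. We must add a penalty that restores compactness and has controlled second variation, although the frame may be very large inside the disc. The $\omega$-area is unsuitable when $d\omega\neq0$, because its second variation contains interior torsion terms. We use instead the energy of the boundary loop, and show that hyperbolicity bounds its second variation linearly in the energy itself. In case (K) we also use the Green energy of the measure $\gamma^*\omega$, which prevents rational curves from bubbling off.

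To deduce Theorem \ref{thm-orbifold}, we apply Theorem \ref{thm-volume} to the Monge--Amp\`ere equations used by Wu and Yau. It is important that the resulting bound on the potentials is pointwise, since Monge--Amp\`ere masses need not be bounded on a Hermitian manifold \cite{XZ}.

\begin{remark}
We prove nothing about the implication from general type to hyperbolicity. We also do not prove that $K_M$ is ample when $M$ is an orbifold, or that an arbitrary compact hyperbolic complex space is Moishezon.
\end{remark}

Section \ref{sect-background} collects the background. Section \ref{sect-discs} contains the estimates for discs and their deformations. Theorem \ref{thm-volume} is proved in Section \ref{sect-volume}, and the remaining results in Section \ref{sect-moishezon}.

\section{Background on orbifolds and holomorphic discs}\label{sect-background}

\subsection{Notation}

We use the definitions of \cite[Section 2]{Puchol}. In particular, charts can be taken of the form $\wt U\to\wt U/\Gamma$, where $\wt U\subset\C^n$ is a ball and $\Gamma$ is a finite subgroup of $U(n)$. The holomorphic tangent bundle is denoted by $TM$. We identify a real $(1,1)$-form $\alpha=\frac{\sqrt{-1}}{2\pi}\sum\alpha_{jk}dz_j\wedge d\bar z_k$ with the Hermitian form $\alpha(v)=\sum\alpha_{jk}v_j\bar v_k$. Norms without a subscript refer to $\omega$. Locally, $\theta=\ddc\log\det(\omega_{jk})$.

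Let $\T=\partial\D$. Let $d\sigma$ and $d\lambda$ be the length measure on $\T$ and the area measure on $\D$, both of total mass one. Thus $\gamma^*\omega=|\gamma'|^2d\lambda$. We denote by $\Max$ the centered Hardy--Littlewood maximal operator on $\T$, which is bounded on $L^2(\T)$. The Green function of $\D$ is
\[
G(\zeta,w)=\log\Big|\frac{1-\zeta\bar w}{\zeta-w}\Big|^2=\log\Big(1+\frac{(1-|\zeta|^2)(1-|w|^2)}{|\zeta-w|^2}\Big).
\]
It satisfies
\begin{equation}\label{green-mean}
\int_\T G(r\zeta,w)\,d\sigma(\zeta)=\log\max(r,|w|)^{-2}\leq\log r^{-2}.
\end{equation}
Let $v$ be continuous on $\ol\D$ and smooth on $\D$, with integrable Laplacian. If $\hat v$ is the harmonic extension of $v|_\T$, then
\begin{equation}\label{riesz}
\hat v(\zeta)-v(\zeta)=\int_\D G(\zeta,\cdot)\,\ddc v .
\end{equation}
For $\zeta=0$ this is Jensen's formula. From \eqref{green-mean}, \eqref{riesz} and dominated convergence,
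\begin{equation}\label{flux}
\int_\D\ddc v=\lim_{r\to1}\frac1{\log r^{-2}}\int_\T\big(v(\zeta)-v(r\zeta)\big)\,d\sigma(\zeta).
\end{equation}

\subsection{Holomorphic discs}

A continuous map $\gamma$ from a plane domain to $M$ is \emph{holomorphic} if it has local holomorphic lifts to the charts. Suppose that $\gamma$ meets $M_{reg}$. Then the preimage of the singular set is discrete, and by the identity principle two germs of lifts differ by a unique germ of change of charts. Hence $\gamma$ lifts on every simply connected open set that it maps into a single chart. Where $\gamma$ extends continuously to a smooth boundary arc, so do its lifts, since their cluster sets are finite and connected.

For a holomorphic map $\gamma\colon\D\to M$, set
\[
\beta(\gamma)=\sup_{\zeta\in\D}\,(1-|\zeta|^2)\,|\gamma'(\zeta)|.
\]

\begin{lemma}\label{lem-brody}
If $M$ is hyperbolic, there is $B_0$ such that $\beta(\gamma)\leq B_0$ for every holomorphic map $\gamma\colon\D\to M$ meeting $M_{reg}$.
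\end{lemma}

\begin{proof}
Otherwise Brody's reparametrization \cite{Brody} gives holomorphic maps $\gamma_k$, defined on discs exhausting $\C$ and meeting $M_{reg}$, with $|\gamma_k'(0)|=1$ and $|\gamma_k'|\leq2$. On discs of a fixed small radius they lift to uniformly Lipschitz maps into the charts of a finite atlas. A diagonal subsequence converges, together with these lifts, to a non-constant holomorphic map $\C\to M$.
\end{proof}

\begin{definition}
For $x\in M_{reg}$, let $\Disc_x$ be the set of continuous maps $\gamma\colon\ol\D\to M$ with $\gamma(0)=x$ that are holomorphic on $\D$ and whose local lifts are of Sobolev class $W^{1,2}$ on $\T$. On $\T$ we write $|\gamma'|$ for the speed of the boundary loop. For a smooth real $(1,1)$-form $\alpha$, set
\[
T_\alpha(\gamma)=\int_\D\log|\zeta|^{-2}\,\gamma^*\alpha,\qquad P(\gamma)=\int_\T|\gamma'|^2\,d\sigma .
\]
\end{definition}

Let $\A$ be the algebra of continuous functions on $\ol\D$ that are holomorphic on $\D$ and belong to $W^{1,2}(\T)$. For $f\in\A$, the derivative $f'$ lies in the Hardy space $H^2$, hence in $L^4(\D)$. Its radial limits exist almost everywhere and compute the derivative of $f|_\T$ \cite{Duren}.

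\begin{lemma}\label{lem-chart}
Let $\gamma\in\Disc_x$. There are a contractible Stein open set $W\subset\C\times\C^n$, a map $\Pi\colon W\to M$, and $F\in\A^n$ with graph in $W$, such that $\gamma(\zeta)=\Pi(\zeta,F(\zeta))$. The map $\Pi$ has local lifts that are holomorphic, and locally biholomorphic in the second variable.
\end{lemma}

\begin{proof}
Extend $\gamma$ and its local lifts $\gamma_i$ to $\{|\zeta|<2\}$, making them constant on rays outside $\D$. Take $r_0>0$ smaller than the injectivity radii on suitable compact subsets of the charts of a finite atlas. The germ of change of charts taking $\gamma_i$ to $\gamma_j$ then extends to a holomorphic isometry between the geodesic balls of radius $r_0$ centered at $\gamma_i(\zeta)$ and $\gamma_j(\zeta)$. By uniqueness, these maps satisfy the cocycle condition. So the tubes $\{(\zeta,z):d(z,\gamma_i(\zeta))<r_0\}$ glue to a complex manifold $W_0$, which maps to $M$ and is a holomorphic submersion over $\{|\zeta|<2\}$. If $M$ is a manifold, $W_0$ is simply a neighborhood of the graph of $\gamma$ in $\C\times M$.

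The $\gamma_i$ define a section of $W_0$ that is continuous over $\ol\D$ and holomorphic over $\D$. By Forstneri\v{c}'s theorem \cite[Theorem 1.2]{For}, the image of such a section has a Stein neighborhood that is biholomorphic, by a fiber preserving map, to an open set with convex fibers in a holomorphic vector bundle. Restrict this set to a disc slightly larger than $\D$. There the bundle is trivial, and we obtain $W$, $\Pi$ and $F$. Locally $F$ is a holomorphic function of $(\zeta,\gamma_i(\zeta))$, so $F\in\A^n$.
\end{proof}

In particular $|\gamma'|\in L^4(\D)$, and $T_\alpha(\gamma)$ is well defined.

\subsection{Regularization and the Monge--Amp\`ere equation}

The next two facts are known on manifolds. We explain why their proofs apply to orbifolds. For the first one we follow B{\l}ocki and Ko{\l}odziej \cite{BK}.

\begin{lemma}\label{lem-reg}
If $M$ has a bounded $\theta$-plurisubharmonic function $u$, then for each $\e>0$ there is a smooth function $u_\e$ with $\theta+\e\omega+\ddc u_\e>0$.
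\end{lemma}

\begin{proof}
In the charts of a finite atlas write $\theta=\ddc\rho_i$ with $\rho_i$ invariant, and put $v_i(z,\delta)=\sup_{|w-z|\leq\delta}(u+\rho_i)(w)$. This function is invariant and plurisubharmonic in $z$. It is bounded, increasing and convex in $\log\delta$, so multiplying $\delta$ by a fixed factor changes it by $O(1/|\log\delta|)$.

Convolve $v_i(\cdot,\delta)$ with a radial kernel of radius $\delta/2$ and subtract $\rho_i$. This gives smooth invariant $\theta$-plurisubharmonic functions $u_{i,\delta}$. Changes of charts are locally bi-Lipschitz, so $u_{i,\delta}-u_{j,\delta}\to0$ uniformly on compact subsets of the overlaps. Shrink the charts slightly. Choose smooth functions $\chi_i\leq0$, equal to $-1$ near the boundary of the $i$-th chart, whose zero sets cover $M$. For $\e'$ small and then $\delta$ small, a regularized maximum of the functions $u_{i,\delta}+\e'\chi_i$ has the required property.
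\end{proof}

The second fact is Cherrier's theorem \cite{Cher}: \emph{for any Hermitian metric $\omega_0$ and any smooth real function $f$, there is a smooth $v$ such that}
\begin{equation}\label{cherrier}
\omega_0+\ddc v>0,\qquad(\omega_0+\ddc v)^n=e^{v+f}\omega_0^n.
\end{equation}
One uses the continuity method. The linearized operator has the form $\Delta-1$, which is invertible by the maximum principle and Schauder theory. The bounds on $v$ and on its Laplacian come from computations at the extrema of globally defined functions, and the Evans--Krylov and Schauder estimates are local; see also \cite{TW}. On an orbifold each of these computations is made with invariant functions in a chart, so \eqref{cherrier} is solvable there too.

\section{Estimates for holomorphic discs}\label{sect-discs}

In this section we fix an admissible pair $(\psi,\omega')$. The letter $C$ denotes constants depending only on $M$, $\omega$, $\psi$ and $\omega'$. Constants $C_b$ may also depend on a number $b>0$. None of them depends on $x$, on $\gamma$, or on the choices made in Lemma \ref{lem-chart}.

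\subsection{Boundary behavior}

For $\gamma\in\Disc_x$ and $\zeta\in\T$, set $N(\zeta)=\sup_{0\leq r<1}|\gamma'(r\zeta)|$. If $\beta(\gamma)\leq b$, then
\begin{equation}\label{radial}
\int_0^1|\gamma'(r\zeta)|^2\,dr\leq\int_0^\infty\min\big(N(\zeta),b/y\big)^2\,dy=2b\,N(\zeta).
\end{equation}
This bound is linear in $N$, which will be essential.

\begin{lemma}\label{lem-max}
If $\gamma\in\Disc_x$ and $\beta(\gamma)\leq b$, then
\begin{equation}\label{maximal}
\int_\T N^2\,d\sigma\leq C_b\,\big(1+P(\gamma)\big).
\end{equation}
For all $b,p>0$, the set $\{\gamma\in\Disc_x:\beta(\gamma)\leq b,\ P(\gamma)\leq p\}$ is compact for uniform convergence. On this set $P$ is lower semicontinuous and every $T_\alpha$ is continuous.
\end{lemma}

\begin{proof}
Choose a finite atlas and $\e_0>0$ such that every point of $M$ has a lift whose Euclidean $2\e_0$-ball lies in a fixed compact subset of a chart. Let $I\subset\T$ be an arc of length at most $1$, with midpoint $\zeta_0$ and harmonic measure $h_I$. For $\frac12\leq s<1$, the set $D_s=\{h_I>s\}$ is a lens bounded by $I$ and another circular arc. For $s=\frac12$, that arc is a hyperbolic geodesic.

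\emph{Claim.} For each $\e\leq\e_0$ there is $\delta=\delta(\e,b)\in(0,1)$ with the following property. If the path $\gamma|_I$ has length at most $\delta$, then $\gamma$ has a lift $f$ on $D_{1/2}$ with $|f-f(\zeta_0)|\leq\e$.

The argument is that of Lehto and Virtanen for normal functions \cite{LV}. Take a lift $f$ near $\zeta_0$ in a chart as above, and continue it along $I$. Then $|f-f(\zeta_0)|\leq C\delta<\e$ on $I$, if $\delta$ is small. By continuity, there is a smallest $s\in[\frac12,1)$ such that $f$ continues to $D_s$ with $|f-f(\zeta_0)|\leq\e$. The harmonic measure of $I$ in $D_s$ is $t=(h_I-s)/(1-s)$, and the two-constants theorem gives
\[
|f-f(\zeta_0)|\leq\e\,(C\delta/\e)^t\quad\text{on }D_s.
\]
Let $0<\kappa\leq\frac12$. Map $\D$ onto the upper half-plane so that $h_I=\arg/\pi$. Along a circle centered at $0$, a point of $D_s$ with $t<\kappa$ is joined to $\{t=\kappa\}$ by a path in $D_s$ of hyperbolic length at most
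\[
\int_{\pi s}^{\pi s+\pi\kappa(1-s)}\frac{d\phi}{\sin\phi}\leq\pi\kappa .
\]
Since $\beta(\gamma)\leq b$, we get $|f-f(\zeta_0)|\leq\e(C\delta/\e)^\kappa+Cb\kappa$ on all of $D_s$. Choose $\kappa$, and then $\delta$, so that this is at most $\e/2$. If $s>\frac12$, the uniform continuity of $\gamma$ would allow us to decrease $s$. Hence $s=\frac12$, and the claim holds.

Now take $\e=\e_0$ and a point $\zeta_0$ where $\mu=1+(\Max|\gamma'|)(\zeta_0)$ is finite. The claim applies to the arc $I$ of length $\delta/\mu$ centered at $\zeta_0$. We have
\begin{equation}\label{lipschitz}
|f(\zeta)-f(\zeta_0)|\leq C_b\,\mu\,|\zeta-\zeta_0|
\end{equation}
on $\partial D_{1/2}$. On $I$ this follows from the definition of $\mu$. On the other arc it holds because $|\zeta-\zeta_0|\geq\delta/(C\mu)$ there. The function $|f-f(\zeta_0)|^{1/2}$ is subharmonic, while $\mathrm{Re}\,(1-\zeta/\zeta_0)^{1/2}$ is harmonic and comparable to $|\zeta-\zeta_0|^{1/2}$. By the maximum principle, \eqref{lipschitz} holds on $D_{1/2}$ with a larger constant.

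Cauchy's estimate now gives $|\gamma'(r\zeta_0)|\leq C_b\mu$ for $1-r\leq\delta/(C\mu)$. For the other values of $r$, the same bound follows from $\beta(\gamma)\leq b$. Thus $N\leq C_b(1+\Max|\gamma'|)$, which proves \eqref{maximal}.

If $P(\gamma)\leq p$, the length of $\gamma|_I$ is at most $(2\pi p|I|)^{1/2}$. The claim, with $\e$ arbitrary, gives equicontinuity at the points of $\T$, and the bound on $\beta$ gives it on $\D$. So every sequence has a subsequence whose local lifts converge uniformly, and weakly in $W^{1,2}$ on $\T$. This proves compactness and the semicontinuity of $P$. Finally, by \eqref{maximal}, the annulus $r<|\zeta|<1$ contributes $O(1-r)$ to $T_\alpha$, uniformly on our set. Hence $T_\alpha$ is continuous.
\end{proof}

\subsection{Frames that are unitary on the boundary}

Let $\gamma\in\Disc_x$, with $\Pi$ and $F$ as in Lemma \ref{lem-chart}. The derivative of $\Pi$ in the second variable identifies $\gamma^*TM$ with $\ol\D\times\C^n$. On $\T$, the metric $\omega'$ becomes a positive definite matrix function of class $W^{1,2}$. Such a function can be written as $S^*S$ with $S\in GL_n(\A)$. This is the Wiener--Masani factorization \cite{WM}; the factors have the stated regularity because $W^{1,2}(\T)$ is a decomposing Banach algebra in which the trigonometric polynomials are dense \cite{CG}. The columns of $S^{-1}$ form a frame $\xi_1,\dots,\xi_n\in\A^n$ of $\gamma^*TM$ that is $\omega'$-unitary on $\T$.

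Let $H=(\langle\xi_j,\xi_k\rangle_{\omega'})$, and let $\nabla$ be the covariant derivative along $\partial/\partial\zeta$ for the Chern connection of $\omega$. Set
\[
g(\zeta)=\int_\D G(\zeta,\cdot)\,\gamma^*\omega .
\]

\begin{lemma}\label{lem-frame}
We have $e^{-Cg}\,\mathrm{Id}\leq H\leq e^{Cg}\,\mathrm{Id}$ on $\D$. If $\beta(\gamma)\leq b$, then
\begin{equation}\label{tame}
\int_\T|\nabla\xi_j|^2\,d\sigma\leq C_b\,\big(1+P(\gamma)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=\sum c_j\xi_j$, where $c\in\C^n$ is a unit vector. The curvature of $\omega'$ is bounded, so $\ddc\log|\xi|^2_{\omega'}\geq-C\gamma^*\omega$. Hence $\log|\xi|^2_{\omega'}-Cg$ is subharmonic, with boundary values at most $0$. This gives the upper bound on $H$. The lower bound follows in the same way from the dual frame.

The matrix $H$ is a smooth function of $(\zeta,F,\xi_1,\dots,\xi_n)$. Its first derivatives therefore have radial limits at almost every $\zeta\in\T$. The limit of the angular derivative is zero almost everywhere, because $H=\mathrm{Id}$ on $\T$. The limit of the radial derivative is $\lim_{r\to1}(\mathrm{Id}-H(r\zeta))/(1-r)$. Moreover $\partial_\zeta H_{jk}=\langle\nabla'\xi_j,\xi_k\rangle_{\omega'}$, where $\nabla'$ comes from the Chern connection of $\omega'$, and $|(\nabla-\nabla')\xi_j|\leq C|\gamma'||\xi_j|$. Using the bounds on $H$, we obtain almost everywhere on $\T$
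\begin{equation}\label{normal}
|\nabla\xi_j(\zeta)|\leq C|\gamma'(\zeta)|+C\liminf_{r\to1}\frac{g(r\zeta)}{\log r^{-2}} .
\end{equation}

We estimate the last term by duality. Let $f\geq0$ be in $L^2(\T)$. The function $\zeta\mapsto G(r\zeta,w)$ is symmetric about $w/|w|$ and decreases away from this point. So \eqref{green-mean} gives
\[
\int_\T G(r\zeta,w)f(\zeta)\,d\sigma(\zeta)\leq\log r^{-2}\cdot(\Max f)(w/|w|).
\]
Integrating against $\gamma^*\omega$ and using \eqref{radial}, we find
\[
\frac1{\log r^{-2}}\int_\T g(r\zeta)f(\zeta)\,d\sigma\leq4b\int_\T(\Max f)\,N\,d\sigma\leq C_b\|f\|_{L^2}\|N\|_{L^2}.
\]
Now \eqref{tame} follows from \eqref{normal}, Fatou's lemma and \eqref{maximal}.
\end{proof}

\subsection{Second variations}

For small $t\in\C$, the discs
\[
\gamma_{j,t}(\zeta)=\Pi\big(\zeta,F(\zeta)+t\zeta\xi_j(\zeta)\big),\qquad1\leq j\leq n,
\]
belong to $\Disc_x$. For a function $\Psi$ on $\Disc_x$, write
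\[
\Lev\Psi=\sum_{j=1}^n\frac{\partial^2}{\partial t\,\partial\bar t}\Psi(\gamma_{j,t})\Big|_{t=0}.
\]
Set $R(\gamma)=|\gamma'(0)|^2$ and $T=T_{\theta_\psi}$.

\begin{lemma}\label{lem-var}
The functions $R$, $T$ and $P$ are smooth along the families $\gamma_{j,t}$. If $\beta(\gamma)\leq b$, then
\[
\Lev R\geq n\,e^{-(T(\gamma)+\psi(x))/n},\qquad\Lev T\leq n,\qquad\Lev P\leq C_b\,\big(1+P(\gamma)\big).
\]
\end{lemma}

\begin{proof}
We have $\gamma_{j,t}'(0)=\gamma'(0)+t\xi_j(0)$ in $T_xM$, so $\Lev R=\sum|\xi_j(0)|^2$. The function $v=\log|\xi_1\wedge\dots\wedge\xi_n|^2+\psi\circ\gamma$ satisfies $\ddc v=\gamma^*\theta_\psi$. On $\T$ it equals $\log(e^\psi\omega^n/\omega'^{\,n})\circ\gamma$, which is non-negative by \eqref{admissible}. Jensen's formula gives $v(0)\geq-T(\gamma)$. The first estimate follows from the inequality between the trace and the determinant of a Gram matrix.

Since $W$ is Stein and contractible, $\Pi^*\theta_\psi=\ddc\varphi$ for a smooth function $\varphi$. By Jensen's formula,
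\[
T(\gamma_{j,t})=\int_\T\varphi(\zeta,F+t\zeta\xi_j)\,d\sigma-\varphi(0,F(0)).
\]
Hence $\Lev T=\sum_j\int_\T\theta_\psi(\xi_j)\,d\sigma\leq n$, again by \eqref{admissible}.

The quantity $|\gamma_{j,t}'|^2$ is a polynomial of degree two in $F'+t(\zeta\xi_j)'$ and its conjugate, with coefficients that are smooth functions of $(\zeta,F+t\zeta\xi_j)$. We may therefore differentiate $P$ under the integral sign. For fixed $\zeta\in\D$, the vector $\gamma_{j,t}'(\zeta)$ is a holomorphic section of $TM$ along the curve $t\mapsto\gamma_{j,t}(\zeta)$. Its covariant derivative at $t=0$ is $\nabla(\zeta\xi_j)$ plus a torsion term bounded by $C|\xi_j||\gamma'|$. The curvature of $\omega$ is bounded, so
\[
\partial_t\partial_{\bar t}|\gamma_{j,t}'|^2\big|_{t=0}\leq C\big(|\nabla(\zeta\xi_j)|^2+|\xi_j|^2|\gamma'|^2\big).
\]
Taking radial limits, this holds almost everywhere on $\T$, where $|\xi_j|\leq C$. The last estimate follows from \eqref{tame}.
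\end{proof}

In case (K), no bound on $\beta$ is given. We obtain one from the area and the Green energy
\[
A(\gamma)=\int_\D\gamma^*\omega,\qquad E(\gamma)=\iint_{\D\times\D}G(\zeta,w)\,\gamma^*\omega(\zeta)\,\gamma^*\omega(w).
\]
Both are finite, because $|\gamma'|^2\in L^2(\D)$. The estimate for $E$ below is a version with boundary of the positivity of the Deligne pairing.

\begin{lemma}\label{lem-kahler}
Let $(M,\omega)$ be a K\"ahler manifold and put $Q=A+E$. Then $\beta$ is bounded on every subset of $\Disc_x$ on which $Q$ is bounded. The function $Q$ is smooth along the families $\gamma_{j,t}$, and
\[
\Lev Q\leq C\,\big(1+A(\gamma)\big).
\]
\end{lemma}

\begin{proof}
If $|\zeta|,|w|\leq\rho\leq\frac18$, then $G(\zeta,w)\geq2\log(1/4\rho)$. So the area of $\gamma$ on $\{|\zeta|\leq\rho\}$ is at most $\big(E(\gamma)/\log(1/4\rho)\big)^{1/2}$. The mean value inequality for holomorphic curves \cite[Lemma 4.3.1]{MS} gives $|\gamma'(0)|\leq C/\rho$ as soon as this area is below a constant depending only on $(M,\omega)$. Since $E$ is invariant under the automorphisms of $\D$, the first assertion follows.

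Put $a_t=|\gamma_{j,t}'|^2$. The map $t\mapsto a_t$ is smooth with values in $L^2(\D)$, because $F'$ and $\xi_j'$ lie in $L^4(\D)$. Hence $A$ and $E$ are smooth in $t$. Set
\[
a=|\gamma'|^2,\qquad c_j=|\zeta\xi_j|^2,\qquad m_j=\langle\zeta\xi_j,\gamma'\rangle ,
\]
so that $|m_j|^2\leq ac_j$. These are the coefficients at $t=0$ of the pull-back of $\omega$ to the $(\zeta,t)$-space. That form is closed, so at $t=0$
\[
\partial_ta_t=\partial_\zeta m_j,\qquad\partial_t\partial_{\bar t}a_t=\partial_\zeta\partial_{\bar\zeta}c_j .
\]

Let $w_j\in W_0^{1,2}(\D)$ be the Green potential of $\partial_\zeta m_j\,d\lambda$. Integration by parts gives
\[
\int_\D|\partial_{\bar\zeta}w_j|^2\,d\lambda=\int_\D\ol w_j\,\partial_\zeta m_j\,d\lambda=-\int_\D m_j\,\ol{\partial_{\bar\zeta}w_j}\,d\lambda .
\]
By the Cauchy--Schwarz inequality, this number is at most $\int|m_j|^2d\lambda\leq\int ac_j\,d\lambda$. With \eqref{riesz} we obtain
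\[
\Lev E=2\sum_j\int_\D\Big(a\,(\hat c_j-c_j)+\ol w_j\,\partial_\zeta m_j\Big)d\lambda\leq2\sum_j\int_\D a\,\hat c_j\,d\lambda\leq CA(\gamma),
\]
because $c_j\leq C$ on $\T$.

Next, $\Lev A=\int_\D\ddc c$, where $c=\sum c_j$. Let $f$ be the trace of $\omega$ with respect to $\omega'$, a smooth positive function on $M$. Then $c=f\circ\gamma$ on $\T$. On $\D$, Lemma \ref{lem-frame} gives
\[
c\geq|\zeta|^2e^{-Cg}f\circ\gamma\geq f\circ\gamma-C\big(\log|\zeta|^{-2}+g\big).
\]
By \eqref{green-mean}, the mean of $g$ on the circle of radius $r$ is at most $A(\gamma)\log r^{-2}$. Applying \eqref{flux} to $c$ and to $f\circ\gamma$, we get
\[
\Lev A\leq\int_\D\gamma^*\ddc f+C\big(1+A(\gamma)\big)\leq C\big(1+A(\gamma)\big).\qedhere
\]
\end{proof}

\section{Proof of the volume estimate}\label{sect-volume}

We first show that on a hyperbolic orbifold the canonical degree of a disc is bounded below.

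\begin{theorem}\label{thm-degree}
If $M$ is hyperbolic, there is $C_0$ such that $T_\theta(\gamma)\geq-C_0$ for all $x\in M_{reg}$ and all $\gamma\in\Disc_x$.
\end{theorem}

\begin{proof}
Choose $k>0$ with $\theta\leq k\omega$. The pair $(n\log k,k\omega)$ is admissible, and for this pair $T=T_\theta$. By Lemma \ref{lem-brody}, the results of Section \ref{sect-discs} hold with $b=B_0$. For $0<\eta\leq1$, consider $\Phi=R-T-\eta P$ on $\Disc_x$. This function vanishes at the constant disc.

By \eqref{radial} and \eqref{maximal}, $|T|\leq C(1+P)^{1/2}$. Since $R\leq B_0^2$, the function $P$ is bounded on $\{\Phi\geq0\}$. By Lemma \ref{lem-max}, $\Phi$ attains its maximum at some disc $\gamma_\eta$, and $\Phi(\gamma_\eta)\geq0$ gives
\[
\eta P(\gamma_\eta)\leq B_0^2-T(\gamma_\eta).
\]
At $\gamma_\eta$ we have $\Lev\Phi\leq0$. By Lemma \ref{lem-var},
\[
k^{-1}e^{-T(\gamma_\eta)/n}\leq1+C\eta\big(1+P(\gamma_\eta)\big)\leq C\big(1+B_0^2-T(\gamma_\eta)\big).
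\]
The left side is exponential in $-T(\gamma_\eta)$ and the right side is linear. Hence $-T(\gamma_\eta)\leq C$, independently of $\eta$ and $x$. For any $\gamma\in\Disc_x$, it follows that
\[
-T(\gamma)-\eta P(\gamma)\leq\Phi(\gamma_\eta)\leq B_0^2+C .
\]
Letting $\eta\to0$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-volume}]
In both cases $T_\theta$ is bounded below on $\Disc_x$. In case (H) this is Theorem \ref{thm-degree}. In case (K), let $u$ be $\theta$-plurisubharmonic and finite at $x$. Jensen's formula on discs of radius $r\to1$ gives $T_\theta\geq u(x)-\sup u$. The function $T=T_{\theta_\psi}$ differs from $T_\theta$ by at most $2\sup|\psi|$, so it is bounded below too.

Let $Q=0$ in case (H), and $Q=A+E$ in case (K). For $s,\eta\geq0$, set
\[
\Phi_{s,\eta}=R-T-sQ-\eta P,\qquad m(s,\eta)=\sup_{\Disc_x}\Phi_{s,\eta}.
\]
Since $R\leq B(x)^2$, we have $0\leq m(s,\eta)\leq m(0,0)<\infty$. The functions $P$ and $Q$ are finite and non-negative, so
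\begin{equation}\label{limits}
\lim_{\eta\to0}m(s,\eta)=m(s,0),\qquad\lim_{s\to0}m(s,0)=m(0,0).
\end{equation}

Let $s,\eta>0$. On $\{\Phi_{s,\eta}\geq0\}$ we have $Q\leq m(0,0)/s$ and $P\leq m(0,0)/\eta$. By Lemma \ref{lem-brody} or Lemma \ref{lem-kahler}, $\beta$ is bounded on this set by a number $b(s)$ that does not depend on $\eta$. By Fatou's lemma, $Q$ is lower semicontinuous. So Lemma \ref{lem-max} shows that $\Phi_{s,\eta}$ attains its maximum at some disc $\gamma$. For this disc,
\begin{equation}\label{small}
T(\gamma)\leq B(x)^2,\qquad\eta P(\gamma)\leq m(s,0)-m(s,\eta),\qquad sQ(\gamma)\leq m(0,0)-m(s,\eta).
\end{equation}
The inequality $\Lev\Phi_{s,\eta}\leq0$, together with Lemmas \ref{lem-var} and \ref{lem-kahler}, gives
\[
e^{-(B(x)^2+\psi(x))/n}\leq1+Cs\big(1+Q(\gamma)\big)+C_{b(s)}\,\eta\big(1+P(\gamma)\big).
\]
Let first $\eta\to0$ and then $s\to0$. By \eqref{limits} and \eqref{small}, the last two terms disappear. Hence $B(x)^2+\psi(x)\geq0$.
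\end{proof}

\section{Moishezon orbifolds and varieties of general type}\label{sect-moishezon}

\subsection{Hyperbolic orbifolds}

\begin{proof}[Proof of Theorem \ref{thm-orbifold}]
Let $\pi\colon Y\to M$ be the bundle of frames of $TM$. The local groups act freely on frames, so $Y$ is a connected complex manifold. The function $\rho(v_1,\dots,v_n)=\log|v_1\wedge\dots\wedge v_n|^2$ satisfies $\ddc\rho=\pi^*\theta$. Define
\[
\wt\rho(y)=\inf_\gamma\int_\T\rho\circ\gamma\,d\sigma ,
\]
where $\gamma$ runs over the holomorphic maps from neighborhoods of $\ol\D$ to $Y$ with $\gamma(0)=y$. By the Poletsky--Rosay theorem \cite{Rosay}, which holds on every connected complex manifold, $\wt\rho$ is plurisubharmonic or identically $-\infty$.

Jensen's formula gives $\wt\rho(y)-\rho(y)=\inf_\gamma T_\theta(\pi\circ\gamma)$. This difference is invariant under $GL_n(\C)$ and is non-positive. By Theorem \ref{thm-degree} it is at least $-C_0$ over $M_{reg}$, hence everywhere by upper semicontinuity. It therefore descends to a bounded $\theta$-plurisubharmonic function on $M$. This is the first assertion, and Lemma \ref{lem-reg} shows that $K_M$ is nef.

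Let $0<\e\leq1$. By Lemma \ref{lem-reg} and \eqref{cherrier}, there is a smooth function $\psi_\e$ such that
\[
\omega_\e:=\theta_{\psi_\e}+\e\omega>0,\qquad\omega_\e^n=e^{\psi_\e}\omega^n .
\]
At a maximum of $\psi_\e$ we have $\omega_\e\leq\theta+\omega$, so $\psi_\e$ is bounded above independently of $\e$. The pair $(\psi_\e,\omega_\e)$ is admissible. Theorem \ref{thm-volume} gives $\psi_\e\geq-B_0^2$ on $M_{reg}$, hence on $M$.

In each chart of a finite atlas, $0<\omega_\e\leq\ddc(\psi_\e+C|z|^2)$ with $C$ independent of $\e$. These potentials are uniformly bounded. The Chern--Levine--Nirenberg inequality therefore gives a constant $C_1$, independent of $\e$, with
\[
\int_M\omega_\e^{n-1}\wedge\omega\leq C_1 .
\]

The form $\theta_{\psi_\e}=\omega_\e-\e\omega$ is the Chern form of a smooth metric on $K_M$. Let $M(\leq1)$ refer to this metric, and let $\mu_1,\dots,\mu_n>0$ be the eigenvalues of $\e\omega$ with respect to $\omega_\e$. On $M(\leq1)$, at most one $\mu_j$ exceeds $1$, and $\prod(1-\mu_j)\geq1-\sum\mu_j$. Outside $M(\leq1)$ we have $1-\sum\mu_j\leq0$. Hence
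\[
\int_{M(\leq1)}\theta_{\psi_\e}^n\geq\int_M\big(\omega_\e^n-n\e\,\omega_\e^{n-1}\wedge\omega\big)\geq e^{-B_0^2}\int_M\omega^n-nC_1\e .
\]
This is positive for small $\e$. By \eqref{morse} and the criterion of \cite{Puchol}, $K_M$ is big and $M$ is a Moishezon orbifold.
\end{proof}

\subsection{K\"ahler manifolds}

In Theorem \ref{thm-kahler} the canonical bundle need not be nef, so the equations above are not available. We replace them by a duality argument in the manner of Lamari \cite{Lam}.

\begin{proof}[Proof of Theorem \ref{thm-kahler}]
Let $\omega$ be a K\"ahler form. The Kobayashi--Royden metric is upper semicontinuous \cite{Roy}, so the sets $\{B\leq b\}$ are closed. Fix $b$ such that this set has positive measure. On a uniruled manifold $B$ is infinite at a general point, so $M$ is not uniruled. Therefore $K_M$ is pseudoeffective, by \cite{BDPP} when $M$ is projective and by \cite{Ou} in general. Choose a $\theta$-plurisubharmonic function $u\not\equiv-\infty$, and set
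\[
Z=\{B\leq b\}\cap\{u>-\infty\},\qquad\kappa=e^{-b^2/n}.
\]
The set $Z$ has positive measure, and condition (K) holds at each of its points.

For a smooth strictly positive $(n-1,n-1)$-form $\Omega$, define at each point
\[
\nu(\Omega)=\inf\{\alpha\wedge\Omega\ :\ \alpha>0,\ \alpha^n=\omega^n\}.
\]
In a unitary frame, $\nu(\Omega)$ is a constant multiple of $(\det\Omega)^{1/n}\omega^n$. It is a smooth volume form, concave and homogeneous of degree one in $\Omega$. We claim that
\begin{equation}\label{dual}
\int_M\theta\wedge\Omega\geq\kappa\int_Z\nu(\Omega)\qquad\text{whenever }\ddc\Omega=0 .
\end{equation}

Write $\nu=\nu(\Omega)$ and $c_0=\int_M\theta\wedge\Omega\big/\int_M\nu$. We have $c_0\geq0$ by pseudoeffectivity. The elliptic operator $v\mapsto(\ddc v\wedge\Omega)/\nu$ has index zero, and its kernel consists of the constants. Since $\ddc\Omega=0$, its image consists of the functions of $\nu$-mean zero. So there is a smooth $\psi_0$ with $\theta_{\psi_0}\wedge\Omega=c_0\nu$. Let $c>c_0$. The equation
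\[
\ddc v\wedge\Omega=\big(e^{(\psi_0+v)/n}-c\big)\nu
\]
has a constant subsolution below a constant supersolution, hence a smooth solution. For $\psi=\psi_0+v$ we get
\[
\theta_\psi\wedge\Omega<e^{\psi/n}\nu,\qquad\int_Me^{\psi/n}\nu=c\int_M\nu .
\]
By the definition of $\nu$, the first inequality implies $\theta_\psi^n<e^\psi\omega^n$ wherever $\theta_\psi>0$. Let $\theta_\psi^+$ be the continuous form obtained from $\theta_\psi$ by replacing its negative eigenvalues with respect to $\omega$ by zero. Then $(\theta_\psi^+)^n<e^\psi\omega^n$ everywhere. If $\omega'$ is a smooth form slightly larger than $\theta_\psi^+$, the pair $(\psi,\omega')$ is admissible. Theorem \ref{thm-volume} gives $e^{\psi/n}\geq\kappa$ on $Z$. Hence $c\int_M\nu\geq\kappa\int_Z\nu$, and letting $c\to c_0$ proves \eqref{dual}.

Consider the space of pairs $(\Omega,t)$, where $\Omega$ is a smooth real $(n-1,n-1)$-form and $t$ is real. By \eqref{dual}, the open convex set and the linear subspace
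\[
\Big\{\Omega>0,\ t<\kappa\int_Z\nu(\Omega)\Big\},\qquad\Big\{\ddc\Omega=0,\ t=\int_M\theta\wedge\Omega\Big\}
\]
are disjoint. The Hahn--Banach theorem gives a continuous linear form that is positive on the first and zero on the second. Both sets contain points with $\Omega=\omega^{n-1}$, so we can normalize this form as $\langle\Theta,\Omega\rangle-t$, where $\Theta$ is a real $(1,1)$-current.

The current $\Theta-\theta$ vanishes on all $\ddc$-closed forms. Hence $\Theta$ is closed and represents $c_1(K_M)$. Moreover $\langle\Theta,\Omega\rangle\geq\kappa\int_Z\nu(\Omega)$ for all $\Omega>0$, so $\Theta$ is positive. Multiplying $\Omega$ by positive functions, we get $\Theta\wedge\Omega\geq\kappa\,\mathbf 1_Z\,\nu(\Omega)$ as measures. Take absolutely continuous parts, and let $\Omega$ run over a countable dense set of positive forms. This yields $\Theta_{ac}^n\geq\kappa^n\omega^n$ almost everywhere on $Z$.

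By Boucksom's theorem \cite[Theorem 1.2]{Bou}, the volume of a pseudoeffective line bundle on a compact K\"ahler manifold is the supremum of $\int_M\Theta_{ac}^n$ over the closed positive currents $\Theta$ in its first Chern class. Therefore
\[
\mathrm{vol}(K_M)\geq e^{-b^2}\int_Z\omega^n>0 .\qedhere
\]
\end{proof}

\subsection{The conjectures of Kobayashi and Lang}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $M$ be a compact connected hyperbolic complex manifold. By Theorem \ref{thm-orbifold}, $M$ is Moishezon and $K_M$ is big. A Moishezon manifold without rational curves is projective \cite[Corollary 1.4.6]{BCHM}, so $M$ is projective.

Ampleness follows by a standard argument, as in \cite{DT}. Write $K_M\sim_{\mathbb Q}D_1+D_2$, with $D_1$ ample and $D_2$ effective. For small rational $\e>0$ the pair $(M,\e D_2)$ is klt. As $M$ has no rational curves, the cone theorem shows that $K_M+\e D_2$ is nef. Hence $(1+\e)K_M\sim_{\mathbb Q}\e D_1+(K_M+\e D_2)$ is ample.

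Finally, let $V$ be an irreducible subvariety of positive dimension of a Kobayashi hyperbolic projective variety, possibly singular. Let $\mu\colon\wt V\to V$ be a projective resolution. Since $V$ contains no entire curve, Brody's lemma bounds $|(\mu\circ\gamma)'(0)|$, measured with a Fubini--Study metric, uniformly over all holomorphic maps $\gamma\colon\D\to\wt V$. So the function $B$ of $\wt V$ is finite on the dense open set where $\mu$ is an immersion. By the projective case of Theorem \ref{thm-kahler}, $K_{\wt V}$ is big.
\end{proof}

\end{document}
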